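# Achiral Lefschetz fibrations and the existence of log-symplectic structures on four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed four-manifolds carry a log-symplectic structure with nonempty singular locus. An orientable one does if and only if its intersection form is indefinite. A nonorientable one does if and only if $b_2>0$ and $w_2$ has an integral lift. The main step is to show that every closed oriented indefinite four-manifold is an achiral Lefschetz fibration over $S^2$, with no surgery or stabilization.

## 1. Introduction

All manifolds are smooth. A *log-symplectic structure* on $M^{2n}$ is a Poisson structure $\pi$ such that $\pi^n$ vanishes transversally. It is *bona fide* if the singular locus $\{\pi^n=0\}$ is nonempty, which is automatic when $M$ is nonorientable. An *achiral Lefschetz fibration* is a Lefschetz fibration whose critical points may have either orientation. A closed oriented four-manifold is *indefinite* if $b_2^+>0$ and $b_2^->0$.

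Cavalcanti [C] studied which manifolds are log-symplectic. Etnyre and Fuller [EF] asked which four-manifolds are achiral Lefschetz fibrations.

### Previous results

For closed four-manifolds, the following obstructions are known.

* A log-symplectic manifold has $b_2>0$ (Mărcuț–Osorno Torres [MO]).
* An oriented bona fide log-symplectic manifold is indefinite (Cavalcanti [C, Theorem 4.2]).
* Klaasse [K] computed the characteristic classes of the log-tangent bundle and deduced restrictions on the singular locus.
* Gompf and Stipsicz [GS, Theorem 8.4.13] found an obstruction to achiral Lefschetz fibrations on definite manifolds. Scorpan [S] suggested that further obstructions probably exist.

The general existence results either change the manifold or allow more singularities.

* Every closed oriented $X$ becomes an achiral Lefschetz fibration after surgery on a circle. If $X$ is simply connected, then $X\#(S^2\times S^2)$ and $X\#\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ are such fibrations [EF].
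* Every closed oriented $X$ fibres if circles of fold singularities are also allowed (Gay–Kirby [GK]).
* An achiral Lefschetz fibration with orientable fibre $F$ and $[F]\ne0\in H_2(X;\mathbb R)$ carries a log-symplectic structure with nonempty connected singular locus ([C, Theorem 6.7]; see also [CK]). Hence the surgered manifolds of [EF] are log-symplectic.

To my knowledge, both existence problems were open even for simply connected indefinite manifolds. See [Y, §2.1] for a recent account of the fibration problem.

### New results

**Theorem A.** *Let $M$ be a closed connected four-manifold.*

1. *If $M$ is orientable, it has a bona fide log-symplectic structure if and only if it is indefinite. The singular locus can be taken connected.*
2. *If $M$ is nonorientable, it has a log-symplectic structure if and only if $b_2(M)>0$ and $w_2(M)$ is the reduction of an integral class.*

In particular, existence depends only on the homotopy type, in contrast with symplectic structures. For example, $\mathbb{RP}^4\#\mathbb{CP}^2$ and all closed oriented hyperbolic four-manifolds with $b_2>0$ are log-symplectic.

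**Theorem B.** *Let $X$ be a closed connected oriented indefinite four-manifold, and let $u\in H_2(X;\mathbb Z)$ be a nontorsion class. There is $m\ge1$ such that, for all large $n$, $X$ has an achiral Lefschetz pencil with fibre class $nmu$ and exactly $|(nmu)^2|$ base points.*

*In particular, $X$ has an achiral Lefschetz fibration over $S^2$ with $[F]\neq0\in H_2(X;\mathbb R)$.*

The last statement follows because an indefinite unimodular form represents zero.

**Corollary C.** *A closed simply connected four-manifold has an achiral Lefschetz fibration if and only if it is indefinite or is diffeomorphic, up to orientation, to $S^4$ or $\#n\,\mathbb{CP}^2$.*

### Idea of the proof

As in [EF] and [GK], we split $X$ into two pieces and match open books along their common boundary. Stabilizing the open book on the concave piece is the difficulty, and in [GK] it introduces fold circles. We show that a stabilization can instead be made by using up one positive and one negative base point (§3).

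Near a surface of positive or negative square, we create arbitrarily many base points of that sign without changing the open book (§4). An indefinite manifold contains surfaces of both kinds, so the number of base points needed is fixed while the supply is unlimited. The nonorientable case uses an equivariant version of the argument.

The cancellation of opposite base points is modelled on Matsumoto's fibration of $S^4$ [Ma]. Section 4 is a local relative of degree doubling for Lefschetz pencils [AK].

## 2. Pencils and boxes

Write $S^2=\mathbb C\cup\{\infty\}$. A *pencil* on an oriented four-manifold is a smooth map $f$ to $S^2$, defined away from finitely many *base points*, with the following local models.

* Near a base point, $f=z_1/z_2$.
* Near a critical point, $f=z_1z_2$ in an oriented chart of $S^2$.

Such a point is *positive* or *negative* according to the orientation of the chart $(z_1,z_2)$. Fibres include the base points and are oriented as preimages. Critical values can be made distinct by a small perturbation. A pencil without base points is an achiral Lefschetz fibration. On a closed connected manifold the fibres of a pencil are connected: blow up the base points and apply [GS, Proposition 8.1.9].

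Away from base points and critical points, the tangent bundle is the sum of oriented plane bundles $\ker df\oplus f^*TS^2$. This defines a $\mathrm{spin}^c$ structure $\mathfrak s_f$, which extends uniquely over the omitted points.

**Definition.** A *box* over a closed disc $D\subset S^2$ is a compact connected oriented four-manifold with corners $H$, with $\partial H=\partial_vH\cup\partial_hH$, together with a smooth map $f:H\to D$ such that:

* $\partial_vH=f^{-1}(\partial D)$, and $f$ is a submersion near $\partial H$;
* $f|_{\partial_hH}$ is a submersion onto $D$;
* every component of $\partial H$ meets $\partial_hH$.

No condition is imposed on the interior critical points. After rounding corners, $\partial H$ carries an open book, with binding neighbourhood $\partial_hH$ and mapping torus $\partial_vH$.

A box is *Lefschetz* if all its critical points have the model above. It is *admissible* if $\mathfrak s_f|_{\partial H}$ extends over $H$. Two boxes are *equivalent* if an orientation-preserving diffeomorphism between them matches their open books.

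We use the following standard facts.

**(F1)** The open book determines the germ of $f$ along $\partial H$ up to isotopy. Thus equivalent boxes over $D$ are related by a diffeomorphism that intertwines their maps near the boundary [GK, §2].

**(F2)** Let $\alpha$ be a properly embedded arc in a page. Attach $(\text{band})\times D$ to $\partial_hH$, where the core $\beta$ of the band joins the ends of $\alpha$. Then attach a Lefschetz 2-handle of either sign along $\alpha\cup\beta$. The two handles cancel. The resulting *stabilized box* is diffeomorphic to $H$, and its open book is obtained by plumbing a Hopf band of that sign along $\alpha$ [EF, §2].

**(F3)** Every compact connected oriented four-manifold built from handles of index at most 2 is a Lefschetz box (Harer [H]; a proof is sketched in [EF, §2]).

**(F4)** Two open books on a closed connected oriented three-manifold become isotopic after plumbing positive and negative Hopf bands if and only if their plane fields are homologous (Giroux–Goodman [GG, Theorem 1]). Equivalently, the plane fields induce the same $\mathrm{spin}^c$ structure. On the boundary of a box, the plane field is the field of complex tangencies, and it induces $\mathfrak s_f|_{\partial H}$.

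The next lemma is the rotation number argument of [EF]. We include it because we need $\mathrm{spin}^c$ structures rather than Chern classes.

**Lemma 2.1.** *In (F3), the Lefschetz box can be chosen to induce any given $\mathrm{spin}^c$ structure.*

*Proof.* By (F3), the manifold is $P\times D$ with Lefschetz handles attached along curves $c_i$ in distinct pages. A framing of $TP$ trivializes the tangent bundle of $P\times D$. Any $\mathrm{spin}^c$ structure can be identified with the trivial one on $P\times D$. It is then determined by its relative Chern numbers $m_i$ on the handles, and the parity of each $m_i$ is fixed. For $\mathfrak s_f$, the number $m_i$ is the rotation number of $c_i$, up to a constant of the local model. So it suffices to change one $m_i$ by $+2$ or by $-2$, as desired.

Join one side of $c_i$ to $\partial P$ by an arc otherwise disjoint from $c_i$. At its end, take the boundary sum with one positive and one negative Hopf annulus. Extend the framing so that the two new handles have relative Chern number zero. This amounts to taking the boundary sum of $P\times D$ with two four-balls.

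Replace $c_i$ by its band sum, along the arc, with the cores of both annuli. These cores are unknots in the new summands, with page framings $-1$ and $+1$. Hence the framed attaching link is unchanged up to isotopy. Each band sum changes the rotation number by one, with a sign determined by the side of $c_i$ used. So $m_i$ changes by $\pm2$, and the other $m_j$ do not change.

At least one side of $c_i$ can be joined to $\partial P$ initially. After one such step, both sides can. Both signs are therefore available. ∎

**Definition.** A *partial pencil* on a closed connected oriented $X$ is a smooth map $f$ to $S^2$, defined away from finitely many base points, together with boxes in $X$ over disjoint discs. The boxes contain no base points, and $f$ must be a pencil on a neighbourhood of the complement of their interiors.

The *fibre class* is the Poincaré dual of the pullback of the generator of $H^2(S^2)$. Changing $f$ inside a box, relative to its boundary and with values in its disc, does not change this class.

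For a box $H$ over $D$, the *outer fibre* $R$ is the closure of $f^{-1}(z)\setminus H$. Here $z\in\operatorname{int}D$ is a regular value of $f$ outside $H$. The surface $R$ contains all the base points, and its boundary is the binding. Up to parallel transport it does not depend on $z$.

**Shrinking.** We may replace $D$ by any smaller disc $D'\subset\operatorname{int}D$. To do so, choose a disc $D_1\subset\operatorname{int}D$ whose interior contains the critical values of $f|_H$. Choose an isotopy $\psi_\tau$, supported in $\operatorname{int}D$, with $\psi_0=\mathrm{id}$ and $\psi_1(D_1)=D'$. Replace $f$ by $\psi_\tau\circ f$ on a fibrewise collar $\partial_hH\times[0,1]$, and by $\psi_1\circ f$ on the rest of $H$. The part over $D'$ outside the collar is an equivalent box, and the outer fibre only gains a collar.

We may therefore assume, whenever needed, that no critical point outside $H$ maps into $D$.

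## 3. Using up base points

Let $p_+$ and $p_-$ be base points of opposite signs. Delete small coordinate balls around them and insert a *neck* $S^3\times I$, mapped to $S^2$ by the Hopf map. Since the signs are opposite, the orientation extends. We obtain a partial pencil on $X'=X\#(S^1\times S^3)$. In each fibre, the discs around $p_+$ and $p_-$ are replaced by a tube.

**Lemma 3.1.** *Let $c\subset X'$ be an embedded circle meeting the neck in one segment $\{pt\}\times I$. Remove a tubular neighbourhood of $c$ and glue in $D^2\times S^2$ by any diffeomorphism. The result is obtained from $X$ by replacing a four-ball with a four-ball, so it is diffeomorphic to $X$.*

*Proof.* A neighbourhood of the union of the neck and $c$ is a punctured $S^1\times S^3$, with $c=S^1\times\{pt\}$. It replaces a ball of $X$, namely the two coordinate balls joined along an arc. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$ [Gl], so the surgery turns $S^1\times S^3$ into $S^4$. The last assertion follows from Cerf's theorem that diffeomorphisms of $S^3$ extend over the ball. ∎

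**Inserting a pair.** Let $c$ be a simple closed curve in a fibre, away from boxes, base points and critical points. It has a neighbourhood $(\text{annulus})\times\delta$, with $\delta\subset S^2$ a small disc, on which $f$ is the projection.

Let $V\to\delta$ be the fibration with annulus fibre and two critical points of opposite signs, both having the core as vanishing cycle. Its monodromy is trivial relative to the boundary, so it can replace this neighbourhood. The first Lefschetz handle of $V$ produces $B^4$, and the second is attached along a 0-framed unknot. Hence $V\cong D^2\times S^2$, and the replacement is a surgery on $c$. We call it *inserting a pair along $c$*.

**Lemma 3.2.** *Let $H$ be a box of a partial pencil on $X$. Let $x_+,x_-$ be distinct points of its binding. Let $p_\pm$ be a base point of sign $\pm$ in the component of the outer fibre containing $x_\pm$. At the cost of deleting $p_+$ and $p_-$, one can perform either of the following moves.*

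* **Drilling.** *Given a proper arc $\gamma\subset H$ from $x_+$ to $x_-$, replace $H$ by a box diffeomorphic to the complement $H\setminus\nu\gamma$ of a tubular neighbourhood of $\gamma$.*
* **Stabilizing.** *Given an arc $\alpha$ in a page from $x_+$ to $x_-$, and a sign, replace $H$ by the corresponding stabilized box.*

*The result is a partial pencil on $X$ with the same fibre class. The new box can be specified, up to equivalence, from $H$, the arc and the sign alone. It is admissible if $H$ is. The components of the outer fibre containing $p_+$ and $p_-$ become one component, and the other components are unchanged.*

*Proof.* Shrink $D$ so that it contains no outer critical values. Join $x_\pm$ to $p_\pm$ by disjoint arcs in $R$ that avoid the other base points. Insert a neck at $p_\pm$. The two arcs join to form an arc $\beta$ that crosses the neck once. Transporting a band around $\beta$ over $D$ gives a larger box
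$$H_1=H\cup(\text{band}\times D)\subset X'.$$

The outer fibre of $H_1$ is obtained from $R$ in two steps. First delete neighbourhoods of two arcs running in from the boundary, which does not change its topology. Then attach the unused part of the tube, which is a band. This gives the assertion about components, since the remaining steps do not affect the outer fibre.

*Drilling.* Perform surgery on $c=\beta\cup\gamma$ in the interior of $H_1$, and extend $f$ over $D^2\times S^2$ with values in $\operatorname{int}D$. By Lemma 3.1, the ambient manifold is again $X$.

The union of $\nu\gamma$ and the new 1-handle is an $S^1\times D^3$ with core $c$. It meets $H\setminus\nu\gamma$ in $I\times S^2$. Surgery replaces it by $D^2\times S^2$ attached along $I\times S^2$, which is a collar. So the new box is diffeomorphic to $H\setminus\nu\gamma$. Its open book is that of $H_1$. Both $H_1$ and the framed circle $c$ can be specified from $(H,\gamma)$ alone.

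If $H$ is admissible, so is $H_1$. A $\mathrm{spin}^c$ structure on $H_1$ restricts on $\partial\nu c$ to the unique structure with $c_1=0$, and this extends over $D^2\times S^2$. Hence the new box is admissible.

*Stabilizing.* Extend the bundle $\partial_vH_1$ to a subbundle of $f$ over a thin annulus outside $D$. Place $c=\alpha\cup\beta$ in a fibre of this subbundle and insert a pair along it. By Lemma 3.1, the ambient manifold is again $X$.

Enlarge $D$ within the annulus so that it contains the new critical value of the required sign but not the other. Enlarge $H_1$ by the corresponding part of the modified subbundle. The result is $H_1$ with one Lefschetz handle along $c$, which is the stabilized box of (F2). It is admissible if $H$ is, by (F4).

Apart from shrinking, each move changes $(X,f)$ only in a four-ball. The fibre class is therefore unchanged. ∎

Put $r(z)=1/\bar z$. Call a partial pencil *symmetric* if $X$ has a free orientation-reversing involution $\iota$ with $f\circ\iota=r\circ f$. Such an involution exchanges positive and negative base points, and likewise critical points.

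**Proposition 3.3.** *Let $H$ be an admissible box whose binding is divided into two nonempty sublinks $K_+$ and $K_-$. There is a number $n_0$, depending only on these data, with the following property.*

*Suppose $H$ is a box of a partial pencil on $X$. Suppose its outer fibre has exactly two components $R_\pm$, where $\partial R_\pm=K_\pm$ and $R_\pm$ contains at least $n_0$ base points of sign $\pm$.*

1. *If $H$ is the only box, then $X$ has a pencil with the same fibre class in which all base points have the same sign.*
2. *Suppose the partial pencil is symmetric, its boxes are $H$ and $\iota H$, and the number of base points is divisible by four. Then $X$ has a symmetric achiral Lefschetz fibration with the same fibre class.*

*Proof.* We first choose a finite sequence of moves using only $H$ and $K_\pm$.

* Drill an arc from $K_+$ to $K_-$.
* Take a handle decomposition of the resulting box with no 4-handles, and drill out the cocores of its 3-handles one at a time. Their ends can be moved onto the binding, because every boundary component meets it. We obtain an admissible box $H'$ built from handles of index at most 2. In particular, $\partial H'$ is connected.
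* By Lemma 2.1, the manifold $H'$ has a Lefschetz box structure inducing the same $\mathrm{spin}^c$ structure on its boundary. By (F4) and (F2), finitely many stabilizations make $H'$ equivalent to a stabilization of this Lefschetz box, which is again Lefschetz.

Let $N$ be the total number of moves, and put $n_0=2N+2$.

(1) The first move is possible by hypothesis, and it makes the outer fibre connected. It stays connected, so Lemma 3.2 allows all the remaining moves. By (F1), we can then replace $f$ inside the box by a Lefschetz map. This gives a pencil on $X$.

If base points of opposite signs remain, join two of them by an arc in a regular fibre. Insert a neck, close the arc up through the tube, and insert a pair along the resulting circle. By Lemma 3.1, this cancels the two base points without changing $X$ or the fibre class. Repeat until all base points have the same sign.

(2) Perform each move together with its image under $\iota$, always choosing $p_-\ne\iota p_+$. A move takes place in small balls around $p_\pm$ and over a small neighbourhood of $D$, away from all other base points. Since $D\cap r(D)=\emptyset$, it is disjoint from its image.

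The image move affects the outer fibre of $H$ only by replacing the discs around $\iota p_\pm$ with a tube. This preserves connectedness. Each double move uses two base points of each sign, and changes $X/\iota$ only by replacing a ball with a ball. So we can carry out the whole sequence and fill both boxes symmetrically.

The number of remaining base points is divisible by four, and half are positive. Cancel them four at a time. For this, use an arc from $p_+$ to some $p_-\neq\iota p_+$ in a regular fibre off the unit circle, together with its image under $\iota$. ∎

## 4. Creating base points

Let $A$ be a closed connected Riemann surface, and let $k>0$ and $j\ge0$. Choose disjoint sets $\Delta_0,\Delta\subset A$ with $k+j$ and $j$ points. The line bundle $L=\mathcal O(\Delta_0-\Delta)$ has degree $k$. Let $s$ and $q$ be the canonical sections of $\mathcal O(\Delta_0)$ and $\mathcal O(\Delta)$.

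On the total space of $L$, with tautological section $v$, set
$$f=\frac{s}{q\,v}.\tag{1}$$
This is a holomorphic pencil. Its base points are $\Delta_0$ and its critical points are $\Delta$, both on the zero section. Its fibre over $\infty$ is $A$ together with the fibres of $L$ over $\Delta$. Fix a Hermitian metric and put $U_\rho=\{|v|\le\rho\}$.

**Lemma 4.1.** *For every $\rho>0$ and all large $d$, the pencil (1) can be changed in the interior of $U_\rho$ to a pencil such that:*

1. *it has $k(d+1)^2+j(2d+1)$ base points, all positive;*
2. *its fibres over $0$ and $\infty$ are regular, and each meets $U_\rho$ in a connected surface;*
3. *the fibre class is increased by $d[A]$.*

*Proof.* Take $d$ large enough that $E=L^{d+1}\otimes\mathcal O(\Delta)$ is very ample. Let $\kappa(|v|)$ be a cutoff function equal to 1 for $|v|\le\rho/2$ and to 0 near $|v|=\rho$. For $e_0,e_1\in H^0(A,E)$, define sections of the pullback of $E$ by
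$$S_0=s\,v^d+\kappa e_0,\qquad S_1=q\,v^{d+1}+\kappa e_1,$$
and put $f_d=S_0/S_1$.

Choose $(e_0,e_1)$ small and generic. On the shell $\rho/4\le|v|\le\rho$, the map $f_d$ is $C^1$-close to $f$, so it is a submersion without base points. On $U_{\rho/2}$ it is holomorphic. By Sard's theorem, $(S_0,S_1)$ vanishes transversally there. We may also assume that $e_0$ and $e_1$ have simple zeros, distinct from those of $s$ and $q$.

The number of base points is the intersection number of the divisors of $sv^d$ and $qv^{d+1}$, which are disjoint on $\partial U_\rho$. It equals
$$(k+j)(d+1)+jd+kd(d+1)=k(d+1)^2+j(2d+1).$$
This proves assertion 1. The formula for $S_1$ gives assertion 3.

In $U_{\rho/2}$, the fibre over 0 is the smooth reduced curve $sv^d=-e_0$. It is a cyclic cover of
$$\{|e_0|\le(\rho/2)^d|s|\}\subset A,$$
which is $A$ with small discs around $\Delta_0$ removed. The cover is totally ramified at the zeros of $e_0$, so it is connected. In the rest of $U_\rho$, the fibre consists of annuli attached to its boundary. The same argument applies to the fibre $qv^{d+1}=-e_1$ over $\infty$. This proves assertion 2.

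The critical set is a compact analytic subset of $\operatorname{int}U_{\rho/2}$ that misses the base points. Suppose it contained an irreducible curve $C$. Then $f_d$ would be constant on $C$, so one of $S_0,S_1$ would have no zero on $C$. But the compact curve $C$ cannot lie in a fibre of $L$, so the pullback of $E$ has positive degree on it. This is a contradiction, so the critical set is finite.

Near each critical point, add a small generic linear function, cut off where $f_d$ is a submersion. All critical points become nondegenerate, and the fibres over $0$ and $\infty$ are unaffected. ∎

## 5. The oriented case

**Proof of Theorem B.**

*The surfaces.* Since $X$ is indefinite, $u$ lies in a rational plane of signature $(1,1)$. Choose an orthogonal rational basis of this plane with neither vector proportional to $u$. After clearing denominators and torsion, we obtain integral classes $a_\pm$ with
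$$mu=a_++a_-,\qquad a_+\cdot a_-=0,\qquad a_\pm^2=\pm k_\pm,\quad k_\pm>0.$$
Represent them by connected embedded surfaces $A_\pm$. Make these disjoint by tubing away pairs of opposite intersection points.

Near $A_+$ we use the model (1) with $k=k_+$ and $j=0$. Near $A_-$ we use it with $k=k_-$ and $j=0$, through an identification reversing the orientations of both $X$ and $A_-$.

In the complex model, $c_1$ evaluates to $\chi(A)+k$ on $A$. Of this, $f^*TS^2$ contributes $2k$ and $\ker df$ contributes $\chi(A)-k$. Reversing both orientations changes the sign of the first contribution only. Therefore
$$\langle c_1(\mathfrak s_f),A_+\rangle=\chi(A_+)+k_+,\qquad
\langle c_1(\mathfrak s_f),A_-\rangle=\chi(A_-)-3k_-.\tag{2}$$

*The genera.* Choose a $\mathrm{spin}^c$ structure $\mathfrak s$ on $X$. The numbers $\langle c_1(\mathfrak s),A_\pm\rangle$ have the same parities as those in (2). Twisting $\mathfrak s$ by the Poincaré dual of $a_--a_+$ lowers them by $2k_\pm$. Do this until both are at most the numbers in (2).

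Now add trivial handles to $A_\pm$ until equality holds, and use the models for these new surfaces. Each tubular neighbourhood has $H^2\cong\mathbb Z$, so $\mathfrak s\cong\mathfrak s_f$ on it.

*The box.* Scale $s$ to be small, and then choose $\rho$ much smaller. Put
$$N_\pm=\{|v|\le\max(|s|,\rho)\},\qquad H=X\setminus\operatorname{int}(N_+\cup N_-).$$
The manifold $H$ is connected, and its boundary is the union of
$$\partial_vH=\{|v|=|s|\ge\rho\},\qquad \partial_hH=\{|v|=\rho\ge|s|\}.$$
Near this boundary, $f=s/v$ satisfies the conditions for a box over the unit disc. Extend $f$ over the interior of $H$ with values in the open unit disc. We obtain a partial pencil with fibre class $mu$. Its box is admissible, because $\mathfrak s$ provides the required extension.

*Filling the box.* Apply Lemma 4.1, with the same $d$, in both copies of $U_\rho$. This does not change the box. The outer fibre over 0 now has two components $R_\pm\subset N_\pm$, containing $k_\pm(d+1)^2$ base points of sign $\pm$. The fibre class is $(d+1)mu$.

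For all large $d$, Proposition 3.3(1) gives a pencil on $X$ with this fibre class and with all base points of the same sign. Two fibres meet exactly at the base points, with the corresponding signs. So the number of base points is the absolute value of the square of the fibre class. Take $n=d+1$. ∎

**Proof of Theorem A(1).** Necessity is [C, Theorem 4.2]. Sufficiency follows from Theorem B and [C, Theorem 6.7], as stated in §1. ∎

## 6. The nonorientable case

Let $M$ be closed, connected and nonorientable, and put $\lambda=\det TM$. The class $w_1^2$ always has an integral lift, namely $c_1(\lambda\otimes\mathbb C)$.

Suppose $M$ is log-symplectic. Then $b_2(M)>0$ by [MO]. The log-tangent bundle ${}^bTM$ is a symplectic vector bundle [GMP], and ${}^bTM\oplus\lambda\cong TM\oplus\mathbb R$ by [K, §2.1]. Thus $w_2({}^bTM)=w_2(M)+w_1(M)^2$ has an integral lift, and so does $w_2(M)$.

Conversely, assume these two conditions. Let $X$ be the orientation double cover, with deck transformation $\iota$. We construct a symmetric fibration on $X$ and then an invariant log-symplectic form.

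### Step 1. A fundamental domain

*There is a connected compact codimension-zero submanifold $W\subset X$ with*
$$X=W\cup\iota W,\qquad W\cap\iota W=\partial W,$$
*whose interior contains a closed connected oriented surface $A$ with $k=A^2$ positive and even.*

Since $b_2(X)>0$ and $\iota$ reverses orientation, $X$ contains a connected surface of positive square. Generically its image in $M$ has only transverse double points. Take the surface together with a pushoff and resolve their intersections in $X$. The resulting connected surface $A$ has positive even square, and its image in $M$ has an even number of double points.

Each double point lifts to two points of $A\cap\iota A$ with opposite signs. Given two double points, choose lifts of opposite signs. Tube $A$ along an arc in $\iota A$ that joins these lifts and avoids the other intersections. This removes both double points. So we may assume $A\cap\iota A=\emptyset$.

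Choose an $\iota$-odd function that is positive on $A$ and has 0 as a regular value. Its nonnegative set has all the properties required of $W$, except perhaps connectedness. Among all such $W$, choose one with the fewest boundary components.

Suppose it has a component $C$ not containing $A$. Since $X$ is connected, $C$ shares a boundary component with $\iota C'$ for some component $C'\ne C$ of $W$. Replacing $C$ by $\iota C$ then reduces the number of boundary components. Hence $W$ is connected.

Orient $Y=\partial W$ as a boundary. The involution preserves this orientation, so $Z=Y/\iota$ is oriented. Choose a collar $Y\times[-3,3]$ disjoint from $A$, in which $W=\{t\ge0\}$ and $\iota(y,t)=(\iota y,-t)$.

### Step 2. The map near $Y$

By hypothesis, $TM\oplus\lambda$ has a $\mathrm{spin}^c$ structure. It induces one, $\mathfrak s$, on $W$. Since
$$(TM\oplus\lambda)|_Z\cong TZ\oplus(\lambda\otimes\mathbb C),$$
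it also induces one on $Z$. The lift of the latter to $Y$ is $\mathfrak s|_Y$, because $\lambda$ is trivialized on $Y$.

Every $\mathrm{spin}^c$ structure on a closed oriented three-manifold comes from a contact structure (Lutz–Martinet), and hence from an open book [Gi]. After stabilizing, we may assume that this open book has connected binding in each component $Z_i$ of $Z$. Lift it to $Y$ and call its angular function $\theta$.

The binding in $Z_i$ is nullhomologous, so it lifts to two circles $B_i'$ and $B_i''$. They bound the lift of a page, so
$$[B_i']+[B_i'']=0\in H_1(Y).\tag{3}$$
Use the same lifted coordinates $(z,\varphi)\in D^2\times S^1$ near both circles, with $\theta=\arg z$. Choose an $\iota$-invariant function $h:Y\to\mathbb C$ that equals $z$ on these solid tori and is nonzero, with argument $\theta$, elsewhere.

Fix nonzero integers $\ell_i$, to be chosen in Step 3. Define an $\iota$-odd function by
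$$w=\pm\epsilon\,\kappa(|z|)\,e^{\sqrt{-1}\,\ell_i\varphi}$$
near $B_i'$ and $B_i''$ respectively, and by zero elsewhere. Here $\kappa=1$ for $|z|\le1/2$, $\kappa=0$ near $|z|=1$, and $\epsilon$ is small. Put
$$g=\frac{h-w}{\overline{h+w}}:Y\to S^2.$$
Then $g\circ\iota=r\circ g$, and the zeros and poles of $g$ are transverse.

Away from them, $\arg g=\arg(h^2-w^2)$ is a submersion. Where $|z|\le1/2$, this follows by differentiating in $z$ if $z\ne0$, and in $\varphi$ if $z=0$. Elsewhere $\arg g$ is a small perturbation of $2\theta$. Consequently
$$f(y,t)=e^{-t}g(y)$$
is a submersion near $Y$ satisfying $f\circ\iota=r\circ f$.

We claim that $\mathfrak s_f|_Y\cong\mathfrak s|_Y$. Outside the solid tori, $\ker df$ is the oriented tangent plane to the pages, so the two structures agree there. Their difference is therefore dual to a class
$$\sum_i\big(n_i'[B_i']+n_i''[B_i'']\big),$$
with coefficients determined by the local models. The two models belonging to $Z_i$ are identified by the rotation $\varphi\mapsto\varphi+\pi/\ell_i$. Hence $n_i'=n_i''$, and (3) proves the claim. Fix such an isomorphism.

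### Step 3. The fibre over $\infty$

The pole link $K=\{h+w=0\}$ bounds a Seifert surface, namely the closure of a regular level set of $\arg(h+w)$. Push it into $Y\times[0,3)$ so that it agrees with $K\times[0,2]$ for $t\le2$, and orient it as a fibre there.

Let $A'$ be a pushoff of $A$ meeting $A$ in $k$ positive points. Since $W$ is connected, we can tube $A'$ and the components of the Seifert surface together, away from $A$ and $Y\times[0,2]$. We obtain a connected oriented surface $Q$ with boundary $K$, meeting $A$ in $k$ positive points. Put $F=Q\cup A$.

Define $f_0=g$ on $Y\times[0,2]$. On a disc bundle around $A$ that meets $Q$ in $k$ fibres, define $f_0$ by (1), with $j=k$ and $\Delta=Q\cap A$.

To extend $f_0$ as a submersion near the rest of $Q$, with $Q$ as its fibre over $\infty$, we must extend the normal framing already determined by $f_0$. The relative Euler number is
$$2k+2\sum_i\pm\ell_i.$$
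Indeed, $A'$ contributes $k$, and each of the $k$ nodes contributes 1. The Seifert surface contributes zero relative to the framing defined by $h+w$. On each of the two components of $K$ belonging to $Z_i$, the framing defined by $g$ differs from this one by the same number $\pm\ell_i$.

Since $k\neq0$, we can choose the nonzero integers $\ell_i$ so that this Euler number vanishes. Then $f_0$ extends to a pencil near $F$, with fibre $F$ over $\infty$ and all its base points on $A$. Extend it over the rest of $W$ with values in $\mathbb C$.

Put $f=\psi f_0$, where $\psi$ is a positive function on $W$ with the following properties. It equals $e^{-t}$ on a small collar $Y\times[0,\tau]$. On $Y\times[0,1)$ it is a function of $t$ with negative derivative. Everywhere else it equals a small constant $\varepsilon$. Then $f$ is a submersion on $Y\times[0,1)$ and a pencil near $F$. Extend it symmetrically to $X$.

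### Step 4. The genera

On a regular neighbourhood of $Y\cup F$ in $W$, the difference $\mathfrak s-\mathfrak s_f$, relative to the isomorphism fixed on $Y$, is a class
$$(\delta_Q,\delta_A)\in H^2(F,\partial F)\cong\mathbb Z^2.$$
Twice this class is the difference of the relative first Chern classes.

Twisting $\mathfrak s$ by the Poincaré dual of $-A$ leaves it unchanged near $Y$ and lowers both coordinates by $k$. So we may assume that both are nonpositive.

Away from the nodes and base points, the determinant line of $\mathfrak s_f$ restricts to $TF$ on $F$. Adding a trivial handle to $Q$ or $A$, and repeating Step 3 with the same boundary data, therefore lowers its degree on that component by 2. The degree of the determinant line of $\mathfrak s$ is unchanged. Thus the corresponding coordinate increases by 1.

Add handles until $\delta_Q=\delta_A=0$. Then $\mathfrak s\cong\mathfrak s_f$ near $Y\cup F$.

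### Step 5. The fibration

Choose $\eta>0$ small, then $\varepsilon\ll\eta$, and then $\rho$ much smaller still. In $W$, put
$$N=(Y\times[0,\tau])\cup\{|f|\ge\eta\}\cup U_\rho,\qquad H=\overline{W\setminus N}.$$
Within the collar, the sets $\{|f|\ge\eta\}$ shrink as $t$ increases. For $t\ge1$ and outside the collar, $N$ is a thin neighbourhood of $F$. So $N$ is a regular neighbourhood of $Y\cup F$, the map $f$ is a pencil near $N$, and $H$ is connected.

The manifold $H$ is a box over $D=\{|z|\le\eta\}$. Its horizontal boundary consists of solid tori around $g^{-1}(0)\times\{\tau\}$ and solid tori in $\partial U_\rho$ near the base points. It is admissible by Step 4. Together with $\iota H$, it defines a symmetric partial pencil.

Apply Lemma 4.1 in $U_\rho$, and symmetrically in $\iota U_\rho$. The boxes do not change. Let $F_d$ be the new fibre over $\infty$ in $W$, which is connected by Lemma 4.1. The outer fibre of $H$ over 0 has exactly two components:
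$$R_+=\overline{f^{-1}(0)}\cap U_\rho,\qquad
R_-=(g^{-1}(0)\times[0,\tau])\cup\iota F_d.$$
Their boundaries are nonempty and independent of $d$. Each $R_\pm$ contains $k(d+1)^2+k(2d+1)$ base points, all of sign $\pm$. Since $k$ is even, the total is divisible by four. The fibre class has intersection number $(d+2)k\neq0$ with $A$.

For large $d$, Proposition 3.3(2) gives a symmetric achiral Lefschetz fibration $f:X\to S^2$ whose fibre is nonzero in $H_2(X;\mathbb R)$.

### Step 6. The log-symplectic form

This step is an equivariant version of [C, Theorem 6.7]. Perturb $f$ symmetrically so that its critical values are distinct and off the unit circle. Choose a function $\mu:S^2\to\mathbb R$ such that:

* $\mu\circ r=-\mu$, and 0 is a regular value;
* the sign of $\mu$ at each critical value is the sign of the critical point.

Dividing the round area form by $\mu$ gives an $r$-invariant log-symplectic form $\omega_S$.

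Near each critical point, choose complex charts in which $f=z_1z_2$, the target chart is oriented by $\omega_S$, and the fibres have their complex orientation. These exist by our choice of signs, and can be chosen equivariantly.

Since the fibre is homologically essential, the Thurston–Gompf construction gives a closed two-form $\sigma$ with two properties. It is positive on $\ker df$ at every regular point, and it is Kähler in these charts near the critical points. See the proofs of [GS, Theorem 10.2.18] and [C, Theorem 6.7].

The involution preserves the orientation of the fibres, because it reverses those of both $X$ and $S^2$. Averaging therefore makes $\sigma$ invariant while keeping both properties. For $\zeta>0$, set
$$\omega=f^*\omega_S+\zeta\sigma.$$
Near a critical point, $\omega$ is the sum of a nonnegative $(1,1)$-form and a Kähler form, so it is symplectic. On the compact complement of these neighbourhoods,
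$$\omega^2=2\zeta\,f^*\omega_S\wedge\sigma+\zeta^2\sigma^2.$$
The first term is a nowhere vanishing logarithmic volume form, and it dominates for small $\zeta$.

Thus $\omega$ is a closed nondegenerate logarithmic two-form. Its inverse is a log-symplectic structure [GMP, Proposition 20]. It is $\iota$-invariant, so it descends to $M$. This proves Theorem A(2). ∎

## 7. Proof of Corollary C

Existence follows from Theorem B and from blowing up Matsumoto's fibration of $S^4$ [Ma].

Conversely, let $X$ be simply connected and not indefinite, with an achiral Lefschetz fibration. Lifting to the universal cover of the base, we may assume that the base is $S^2$. Since $F^2=0$, we have $[F]=0$. Evaluating the Euler class of $\ker df$ on $F$ shows that $F$ is a torus.

An inessential vanishing cycle gives a sphere of square $\pm1$ in a fibre. Blow all these spheres down. It suffices to show that the resulting manifold $X_0$ is $S^4$.

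The group $H_1(X_0\setminus\nu F)\cong\mathbb Z$ is the quotient of $H_1(F)$ by the vanishing cycles. Hence all vanishing cycles are parallel. The total monodromy is trivial, so there are equally many of each sign, say $p$. Since $2p=\chi(X_0)\ge2$, we have $p\ge1$.

If $p\ge2$, two positive thimbles form a sphere of square $-2$, and two negative thimbles form a sphere of square $+2$. This is impossible, so $p=1$.

Thus $X_0$ is obtained from a torus bundle over $S^2$ by inserting one pair, that is, by surgery on one circle. Such a bundle is $S^1\times L(n,1)$, where $L(0,1)=S^1\times S^2$ and $L(1,1)=S^3$. The surgery kills its fundamental group $\mathbb Z\oplus\mathbb Z/n$. Hence $n=1$ and the circle is a generator, so it is isotopic to $S^1\times\{pt\}$. Therefore $X_0\cong S^4$. ∎
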